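\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\Kur}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Kt}{\widetilde K}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\MU}{MU}
\DeclareMathOperator{\Coef}{Coef}
\DeclareMathOperator{\Tr}{Tr}

\title{Periodicity in the Height for Morava $K$-Theoretic\\ Gromov--Witten Invariants}
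\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an odd prime $p$. At large height $n$, the $K(n)$-valued Gromov--Witten classes of a closed symplectic manifold lie in ordinary mod $p$ homology. We prove that, in every genus and degree, they are eventually periodic in $n$, and that their integral lifts are eventually periodic modulo every power of $p$. The lifts converge $p$-adically if no stable map has an automorphism of order $p^2$. In general there is no convergence: at $p=5$ we exhibit a smooth projective toric variety with a genus-zero three-point invariant equal to $(-1)^n$. Hence no formula independent of $n$ expresses the Morava $K$-theoretic invariants through the integer-valued or cobordism-valued ones. The general results rest on a residue formula for the virtual class of an arbitrary global Kuranishi chart.
\end{abstract}

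\tableofcontents

\section{Introduction}

Stable maps have finite automorphism groups, so classical Gromov--Witten invariants are rational numbers. For general closed symplectic manifolds, two ways of avoiding denominators are known. The first removes the isotropy. Following a proposal of Fukaya and Ono \cite{FO}, Bai and Xu \cite{BX} obtain integer-valued invariants, and Abouzaid and Bai \cite{ABai} obtain invariants in complex cobordism. The second keeps the isotropy and changes the coefficients. Orbifolds satisfy Poincar\'e duality in Morava $K$-theory \cite{GS,Che}. Abouzaid and Blumberg \cite{ABl} used this in Floer theory, and Abouzaid, McLean and Smith \cite{AMS21,AMS24} used it to define $K(n)$-local Gromov--Witten invariants.

For a finite complex $Y$ and large $n$, we have $K(n)_d(Y)=H_d(Y;\F_p)$. The second approach therefore gives a whole sequence of mod $p$ Gromov--Witten classes, one for each large height. Abouzaid, McLean and Smith view this sequence as an approximation to a theory over $\F_p$. They point out that its relation to the Bai--Xu invariants is not understood, even in genus zero \cite[\S1]{AMS24}. Bouaziz, Huq-Kuruvilla and Lee raise the same question for the Abouzaid--Bai invariants \cite[\S1.2]{BHL}.

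The closest earlier work is that of Yan \cite{Yan}, who computes the genus-zero $K(n)$-invariants of Calabi--Yau threefolds from their Gopakumar--Vafa invariants. The answer is the same for all $n\ge2$. In this paper we study the dependence on $n$ for arbitrary targets and genera. We find that it is always eventually periodic, and that it need not be eventually constant.

\subsection{Main results}

Throughout, $p$ is odd. As in \cite{Yan}, $\Kt(n)$ is integral Morava $K$-theory, with coefficients $\Z_p[v_n^{\pm1}]$ and the $p$-typical formal group law $F$ satisfying $[p](x)=px+_Fv_nx^{p^n}$. Its reduction $K(n)$ has the induced orientation.

A \emph{chart over $Y$} is a smooth, stably almost complex global Kuranishi chart $\Kur=(G,\mathcal T,\mathcal E,s)$ with compact zero locus, together with a $G$-invariant map from $\mathcal T$ to a finite complex $Y$. If its virtual dimension is $d$, it has a virtual class $[\Kur]_E\in E_d(Y)$. For large $n$, the Atiyah--Hirzebruch spectral sequence identifies $\Kt(n)_d(Y)$ with $H_d(Y;\Z_p)$, and we write
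\[
 [\Kur]_n:=[\Kur]_{\Kt(n)}\in H_d(Y;\Z_p).
\]
Its reduction modulo $p$ is $[\Kur]_{K(n)}$.

For Gromov--Witten classes, $\Kur$ is the chart of \cite{AMS24} for $\Mb_{g,k}(X,\beta)$, which we call the AMS chart. The space $Y$ is $X^k$, or its product with the coarse space of $\Mb_{g,k}$. Descendants are included, because inserting the Euler class of a complex bundle amounts to adding that bundle to $\mathcal E$.

\noindent\textbf{Periodicity.}

\begin{theorem}\label{thm:periodic}
For every chart $\Kur$ over $Y$ and every $r\ge1$, there are $n_0,P\ge1$ such that
\[
 [\Kur]_{n+P}\equiv[\Kur]_n \pmod{p^rH_d(Y;\Z_p)}\qquad\text{for all } n\ge n_0 .
\]
In particular, for every closed symplectic manifold $X$ and all $g,k,\beta$, the $K(n)$-valued Gromov--Witten class is an eventually periodic function of $n$.
\end{theorem}

No assumption is made on the torsion in the homology of $X$. Periodicity also singles out limits, indexed by the profinite integers.

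\begin{corollary}\label{cor:limit}
For each $\nu\in\widehat\Z$, the classes $[\Kur]_n$ converge in $H_d(Y;\Z_p)$ as $n\to\infty$ with $n\to\nu$ in $\widehat\Z$. The limit is invariant under equivalence and cobordism of charts, is additive and multiplicative, and is the ordinary virtual class when $G$ acts freely. In particular, $\lim_{j\to\infty}[\Kur]_{j!}$ defines canonical Gromov--Witten classes in ordinary homology with coefficients in $\Z_p$.
\end{corollary}

\noindent\textbf{Failure of stabilization.}
The period can be larger than one, already for primary invariants in genus zero.

\begin{theorem}\label{thm:example}
Let $p=5$. There are a smooth projective toric variety $X$, a class $\beta\in H_2(X;\Z)$ and classes $\gamma_1,\gamma_2,\gamma_3\in H^*(X;\Z)$ such that
\[
 \langle\gamma_1,\gamma_2,\gamma_3\rangle^{X,K(n)}_{0,3,\beta}=(-1)^n\in\F_5
 \qquad\text{for all } n\ge6 .
\]
\end{theorem}

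This rules out every height-independent answer to the comparison questions above. Any fixed expression in the Bai--Xu invariants or the Abouzaid--Bai classes of this $X$ disagrees with the $K(n)$-invariant for infinitely many $n$.

\noindent\textbf{Convergence below order $p^2$.}
The sign in Theorem \ref{thm:example} comes from automorphisms of order $25$. Automorphisms of order $p$ cannot produce such an effect.

\begin{theorem}\label{thm:converge}
Suppose that no stabilizer of a point of $s^{-1}(0)$ contains an element of order $p^2$. Then $[\Kur]_n$ converges $p$-adically as $n\to\infty$. In particular, $[\Kur]_{K(n)}$ is independent of $n$ for large $n$.
\end{theorem}

\noindent\textbf{A residue formula for all charts.}
Yan expresses the invariants of local $\PP^1$ as residues on the formal group. We show that every virtual class has such an expression, with input that depends neither on the height nor on the prime. Let $\TT=(S^1)^N$, let $\MU_\TT$ be homotopical equivariant complex cobordism, and write $E^*(B\TT)=E^*[[x_1,\dots,x_N]]$. Let $\omega$ be the invariant differential of the formal group law of $E$, and put
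\begin{equation}\label{eq:kappa}
 \kappa=x_1^{N-1}x_2^{N-2}\cdots x_{N-1}\prod_{i<j}\frac{x_i-_Ex_j}{x_i-x_j}\in E^*(B\TT).
\end{equation}

\begin{theorem}\label{thm:residue}
Let $\Kur$ be a chart over $Y$, and let $m$ be a common multiple of the orders of all elements of stabilizers of points of $s^{-1}(0)$. There are integers $N,K$ and finitely many homogeneous classes $a_i\in\MU^*_\TT$ and $y_i\in\MU_*(Y)$ such that
\[
 [\Kur]_E=\sum_i\Res\Bigg(a_i\,\kappa\,\prod_{j=1}^N\frac{\omega(x_j)}{[m]_E(x_j)^K}\Bigg)\,y_i
\]
for every odd prime $p$ and every HKR theory $E$ at $p$ whose coefficients have no $p$-torsion.
\end{theorem}

HKR theories and residues are recalled in Section \ref{sec:recall}. The theory $\Kt(n)$ is an example.

\subsection{Ingredients and proof strategy}

\noindent\textbf{Main ingredients.}
\begin{enumerate}
\item \emph{Orbifold pushforwards.} We use the pushforward formalism, the Riemann--Roch formula and the comparison of charts from \cite{Yan}. The residue formula for a cyclic group goes back to Strickland \cite{Str}.
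\item \emph{Equivariant cobordism of tori.} We use the freeness theorem of L\"offler and Comeza\~na \cite{Com}, and tom Dieck's localization theorem \cite{tD} in the form given by Sinha \cite{Sin}. The passage from a unitary group to its maximal torus follows an idea of Martin \cite{Mar}.
\item \emph{Finite automata.} The coefficients of a rational power series modulo $p^r$ can be computed from the base-$p$ digits of the exponents \cite{DL,RY}. We adapt this method to exponents that are polynomials in $p^n$.
\end{enumerate}

\noindent\textbf{Proof strategy.}
Put $q=p^n$. Theorem \ref{thm:residue} reduces $[\Kur]_n$ to finitely many residues. Each residue is a coefficient of a quotient of polynomials in Euler classes of characters. To any fixed precision, these Euler classes are polynomials with fixed coefficients whose exponents are polynomials in $q$. The required coefficient is then a weighted count of words of length $n$ read by a fixed automaton, so it is eventually periodic. When $p^2\nmid m$, the residue is instead a sum over the $\F_q$-points of hyperplane complements, and such sums converge.

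For Theorem \ref{thm:example}, we choose $X$ so that part of the obstruction bundle has a transverse section. Its zero locus is the quotient of a Losev--Manin space by $\mu_{25}^2$. The invariant becomes one coefficient of $(x+u)^{127}/(x+_Fu)$. The first correction to the additive law is governed by the polynomial
\[
 \frac{1+\tau^5-(1+\tau)^5}{5}=-\tau(1+\tau)(1+\tau+\tau^2).
\]
Frobenius exchanges the two roots of the last factor, and this is the source of the sign.

\noindent\textbf{Further directions.}
Our example is at the prime $5$, and we do not determine which periodic sequences occur. The example concerns the Gromov--Witten classes themselves. The quantum product of \cite{AMS24} uses corrected classes, and it would be interesting to know whether its isomorphism type can also oscillate.

\subsection{Outline}
Part I proves Theorem \ref{thm:example} in Section \ref{sec:example}. It proves Theorems \ref{thm:periodic} and \ref{thm:converge} and Corollary \ref{cor:limit} in Section \ref{sec:height}. Part II, which does not depend on Part I, supplies the tools. Section \ref{sec:residue} proves Theorem \ref{thm:residue}, and Section \ref{sec:algebra} contains the results on power series and finite fields.

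\part{Computations and Applications}

\section{A toric variety with oscillating invariants}\label{sec:example}

In this section $p=5$, $n\ge6$, $q=5^n$ and $Q=q/5$. We work in $K(n)$ and set $v_n=1$. Lemma \ref{lem:additive} gives $[-1](x)=-x$, $\omega=dx$ and
\begin{equation}\label{eq:add}
 x+_Fh=x+h\qquad\text{whenever } h^Q=0 .
\end{equation}
Moreover $K(n)_{2j}=0$ for $0<j<q-1$. So on a closed complex manifold of dimension less than $q-1$, polynomials in Chern classes integrate as they do in mod $5$ cohomology.

\subsection{The target and its obstruction bundle}

Let
\[
 B=(\PP^1)^{129}\times(\PP^{24})^{64}\times(\PP^{24})^{64}.
\]
For $i=1,2$, let $L_i$ be the pullback of $\OO(-1)$ from the $i$th copy of $\PP^1$. Let $H_{ij}$, for $1\le j\le64$, be the hyperplane bundles of the $i$th block $(\PP^{24})^{64}$, and put $h_{ij}=c_1(H_{ij})$. Define
\[
 \V=\bigoplus_{i=1}^2\Big(L_i^{\oplus2}\oplus\bigoplus_{j=1}^{64}L_i\otimes H_{ij}\Big),
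 \qquad X=\PP(\V\oplus\OO),
\]
where $\PP$ denotes the space of lines. Then $X$ is a smooth projective toric variety, and it contains $B=\PP(\OO)$ with normal bundle $\V$. Since $\dim_\C X=3333$, we have $K(n)^j(X)=H^j(X;\F_5)$ for $0\le j\le6666$.

Let $\beta\in H_2(B)$ have degree $(25,25,1,\dots,1)$ on $(\PP^1)^{129}$ and degree zero on the other factors.

Let $\mathsf p$ be the $16$th power sum in $24$ variables. Write $\mathsf p^4$ as an integer polynomial in the elementary symmetric functions $c_j$. Each monomial $c_{j_1}\cdots c_{j_l}$ has $l\le64$. Replacing it by $h_{i1}^{j_1}\cdots h_{il}^{j_l}$ defines a class $\theta_i\in H^{128}(B;\Z)$. Let $\gamma_1=\gamma_2$ be the point class of $(\PP^1)^{129}$, let $\eta$ be the point class of the third $\PP^1$, and set $\gamma_3=2\eta\,\theta_1\theta_2$. Pull these classes back to $X$ and put
\[
 I_n=\langle\gamma_1,\gamma_2,\gamma_3\rangle^{X,K(n)}_{0,3,\beta}.
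\]

\begin{lemma}\label{lem:chart}
Every genus-zero stable map to $X$ in class $\beta$ lies in $B$. The AMS chart is equivalent to the smooth orbifold $\Mb_{0,3}(B,\beta)$ with obstruction bundle $H^1(\Sigma,f^*\V)$ and the zero section.
\end{lemma}

\begin{proof}
A map to $X$ in class $\beta$ consists of a map $f\colon\Sigma\to B$ in class $\beta$ and a line subbundle of $f^*\V\oplus\OO$ of total degree zero. Every summand of $f^*\V\oplus\OO$ has nonpositive degree on every component, so the same holds for the subbundle. The subbundle therefore has degree zero on every component and is trivial. Each summand of $f^*\V$ is negative on some component, so $H^0(f^*\V)=0$. Thus the subbundle is $\OO$.

For the charts we use the argument of \cite[\S2.1 and Appendix A]{Yan}. It is written there for $\OO(-1)^{\oplus 2}$ over $\PP^1$. It is unaffected by marked points, and the properties of the target that it uses are $H^1(f^*TB)=0$ and $H^0(f^*\V)=0$. Both hold here.

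We recall the argument. Work in the total space of $\V$, with the polarization pulled back from $B$. Take a complex perturbation space $V$ consisting of $\V$-valued forms that are constant along the fibers, large enough to surject onto every $H^1(f^*\V)$. For a map $(f,\xi)$ and $v\in V$, the perturbed equation splits as
\[
 \overline\partial f=0,\qquad \overline\partial\xi+v|_f=0 .
\]
The first equation is regular. The second has a unique solution when $v\in\ker(V\to H^1(f^*\V))$, and has none otherwise. So the thickening is the total space of this kernel bundle over the smooth space of framed stable maps to $B$. The $V$-component of the section is the inclusion of the kernel. Removing this stabilization and the framings leaves the stated chart. The linearized operators along the zero locus are complex linear, so the stable complex structures agree.
\end{proof}

We have $\Mb_{0,3}(B,\beta)=\Mb_{0,3}((\PP^1)^{129},\beta)\times(\PP^{24})^{128}$. Write $f_1,\dots,f_{129}$ for the coordinates of a map to $(\PP^1)^{129}$. Let $\mathcal N$ be the substack of the first factor on which
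\[
 f(p_1)=(0,\dots,0),\qquad f(p_2)=(\infty,\dots,\infty),\qquad f_3(p_3)=1 .
\]
This value of the evaluation map has an open orbit under $\mathrm{PGL}_2^{129}$, so it is a regular value. Hence $\mathcal N$ is a closed complex orbifold representing the insertions $\gamma_1,\gamma_2,\eta$.

Let $\Rc_i=H^1(\Sigma,f_i^*\OO(-1))$ for $i=1,2$. These bundles have rank $24$. By \eqref{eq:add},
\[
 \int_{\PP^{24}}h_{ij}^{\,l}\;e(\Rc_i\otimes H_{ij})=c_l(\Rc_i).
\]
Integrating over $(\PP^{24})^{128}$ therefore gives
\begin{equation}\label{eq:I1}
 I_n=2\int_{\mathcal N}e(\Rc_1)^2\,e(\Rc_2)^2\,\mathsf p(\Rc_1)^4\,\mathsf p(\Rc_2)^4 .
\end{equation}

\subsection{Reduction to a Losev--Manin space}

Let $W$ be defined in the same way as $\mathcal N$, but for maps $g$ of degree $(1,\dots,1)$. Each $g_i$ is nonconstant on exactly one component, which lies on the path from $p_1$ to $p_2$. By stability, the domain is a chain. The map is determined by the points $g_i^{-1}(1)$, and $p_3=g_3^{-1}(1)$. So $W$ is the Losev--Manin space of chains with $129$ possibly coincident points \cite{LM}. It is a smooth projective variety of dimension $128$. The torus $T^2$ acts on it by rescaling $g_1$ and $g_2$.

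\begin{lemma}\label{lem:section}
The bundle $(\Rc_1^\vee\oplus\Rc_2^\vee)^{\oplus2}$ on $\mathcal N$ has a transverse holomorphic section with zero locus $[W/\mu_{25}^2]$. On this locus, $\Rc_i$ is the sum of the $24$ nontrivial characters of the $i$th factor $\mu_{25}$.
\end{lemma}

\begin{proof}
Fix $i\in\{1,2\}$. We have $R^1f_{i*}\OO_\Sigma=0$ because $H^1(\OO_\Sigma)=0$. The sheaf $\mathcal A=f_{i*}\OO_\Sigma$ is torsion-free of rank $25$, because functions are constant on connected contracted subcurves. By cohomology and base change, these sheaves form a bundle of algebras on $\PP^1\times\mathcal N$.

For $b\in\{0,\infty\}$, the fiber $\mathcal A_b$ is a product of local algebras indexed by the connected components of $f_i^{-1}(b)$. The sequence $0\to\mathcal A(-1)\to\mathcal A\to\mathcal A_b\to0$ identifies $\Rc_i$ with $\mathcal A_b/\C$. Hence the functionals
\[
 s_0=\Tr_{\mathcal A_0}-25\,\mathrm{ev}_{p_1},\qquad
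 s_\infty=\Tr_{\mathcal A_\infty}-25\,\mathrm{ev}_{p_2}
\]
are sections of $\Rc_i^\vee$.

Suppose that both vanish. Evaluating them on idempotents shows that $f_i^{-1}(0)$ and $f_i^{-1}(\infty)$ are connected. Every component not contracted by $f_i$ meets both fibers. Since $\Sigma$ is a tree, there is only one such component.

Consider the open substack on which $f_1$ and $f_2$ each have a single noncontracted component. There $f_i=(A_i/B_i)\circ g_i$. The map $g_i$ has degree one and sends $p_1,p_2$ to $0,\infty$. The polynomials $A_i,B_i$ are coprime, with
\[
 A_i\text{ monic of degree }25,\qquad A_i(0)=0,\qquad B_i(0)=1,\qquad \deg B_i<25 .
\]
This factorization is unique up to $\mu_{25}$. So the open substack is $[(W\times U\times U)/\mu_{25}^2]$, where $U$ is the space of such pairs of polynomials.

In these coordinates $\mathcal A_0=\C[z]/(A_i)$. For $1\le j\le24$, the number $s_0(z^j)$ is the $j$th power sum of the roots of $A_i$. By Newton's identities, these numbers are coordinates on the space of polynomials $A_i$. The same argument applies to $s_\infty$ and $z^{25}B_i(1/z)$. Thus the sections cut out $A_i=z^{25}$, $B_i=1$ transversely. There $\Rc_i$ is spanned by $z,\dots,z^{24}$.
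\end{proof}

Write $K(n)^*(BT^2)=\F_5[[x,u]]$, and let $[W]$ be the equivariant pushforward of $1$ from $W$.

\begin{lemma}\label{lem:W}
We have
\[
 [W]=2\Big(\frac{u-x}{xu}\Big)^{127}\Big(\frac1{u-_Fx}-\frac1{u-x}\Big).
\]
\end{lemma}

\begin{proof}
We apply torus localization \cite[\S5.5]{Yan}. On a fixed chain, each of the first two points is alone on its component. Choose $x,u$ to be the tangent weights of these two components at the ends nearer $p_1$. Suppose that the first point precedes the second. Let $a,c,b$ be the numbers of other points before, between and after them, so that $a+c+b=127$.

The fixed component is a product of Losev--Manin spaces, and its normal bundle is the sum of the node-smoothing lines. On the Losev--Manin space with $c\ge1$ points, the cotangent classes at the two ends satisfy $\int\psi_0^j\psi_\infty^{c-1-j}=\binom{c-1}j$, as they do on $\Mb_{0,c+2}$. Put $\Delta=1/x-1/u$. By \eqref{eq:add}, the outer parts of the chain contribute $x^{-a}$ and $(-u)^{-b}$. The middle contributes $1/(u-_Fx)$ if $c=0$, and otherwise contributes
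\[
 \int\frac1{(-x-\psi_0)(u-\psi_\infty)}=-\frac{(-\Delta)^{c-1}}{xu}.
\]
Summing over all distributions of the $127$ points gives
\[
 \frac{\Delta^{127}}{u-_Fx}+\frac{\Delta^{126}}{xu}\sum_{c\ge1}\binom{127}c(-1)^c
 =\Delta^{127}\Big(\frac1{u-_Fx}-\frac1{u-x}\Big).
\]
This expression is symmetric in $x$ and $u$, so the opposite order contributes the same amount.
\end{proof}

\subsection{Evaluation in Morava \texorpdfstring{$K$}{K}-theory}

We need two correction terms of the formal group law; expansions of this kind appear in \cite{BP}. Put $C(a,b)=(a^5+b^5-(a+b)^5)/5$.

\begin{lemma}\label{lem:second}
Modulo $5$ and terms of degree at least $q^2$,
\[
 x+_Fu=x+u+C(x^Q,u^Q)+C\big(x^Q+u^Q,\ \epsilon\big),\qquad \epsilon=(F(x,u)-x-u)^Q .
\]
\end{lemma}

\begin{proof}
Work over $\Z_5$. By \eqref{eq:log}, $F=x+u+\ell_1(x^q+u^q-F^q)$ in degrees below $q^2$, and $5\ell_1\equiv1\pmod5$. From $F^Q\equiv x^Q+u^Q+\epsilon\pmod5$ we get $F^q\equiv(x^Q+u^Q+\epsilon)^5\pmod{25}$. Finally, $\epsilon^5$ has order at least $q^2$.
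\end{proof}

From now on put $y=x^{q-1}$ and $z=y^Q$, so that $x^{q^2}=xyz^5$.

\begin{lemma}\label{lem:power}
In $K(n)^*(B\mu_{25})=\F_5[x]/(x^{q^2})$, we have $\mathsf p(\Rc_1)^4=x^{64}y^{64}z^4$.
\end{lemma}

\begin{proof}
The nonzero classes modulo $25$ are $5\zeta$ and $\zeta(1+5s)$, where $\zeta\in\mu_4\subset\Z_5$ and $s\in\mu_4\cup\{0\}$. The corresponding Chern roots are $\zeta xy$ and $\zeta(x+_Fsx^q)$. By Lemma \ref{lem:second}, in which $\epsilon$ now vanishes,
\[
 x+_Fsx^q=x\big(1+sy+y\,C(1,sz)\big)\equiv x\big(1+sy(1-z)\big)\pmod{xyz^2}.
\]
The coefficients $\binom{16}4,\binom{16}8,\binom{16}{12}$ are divisible by $5$, so $\sum_{s\in\F_5}(1+sY)^{16}=-Y^{16}$. Therefore
\[
 \mathsf p(\Rc_1)\equiv-x^{16}y^{16}\big(1-(1-z)^{16}\big)\equiv-x^{16}y^{16}z\pmod{x^{16}yz^2}.
\]
In the fourth power, every error term is divisible by $xyz^5=0$.
\end{proof}

\begin{lemma}\label{lem:digits}
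Let $\sigma=\tau+\tau^{-1}$. The constant term of
\[
 \sigma^2(\sigma+2)^{Q-64}(\sigma+1)^{2Q-127}\in\F_5[\tau^{\pm1}]
\]
is $(-1)^{n-1}$.
\end{lemma}

\begin{proof}
Define $\Lambda(\sum f_j\tau^j)=\sum f_{5j}\tau^j$. This operator preserves constant terms and satisfies $\Lambda(fg^5)=\Lambda(f)g$. It sends $1,\sigma,\sigma^2,\sigma^3,\sigma^4$ to $1,0,2,0,1$. The base-$5$ digits in positions $0,\dots,n-1$ are
\[
 Q-64:\ (1,2,2,4,4,\dots,4,0),\qquad 2Q-127:\ (3,4,4,3,4,\dots,4,1).
\]
Start with $f=\sigma^2$. For each pair of digits $(i,j)$ except the last, replace $f$ by $\Lambda(f\,(\sigma+2)^i(\sigma+1)^j)$. The products needed are
\begin{align*}
 (\sigma+2)(\sigma+1)^3&=\sigma^4+4\sigma^2+2\sigma+2,\\
 (\sigma+2)^2(\sigma+1)^4&=\sigma^6+3\sigma^5+\sigma^4+4\sigma^3+\sigma^2+4,\\
 (\sigma+2)^4(\sigma+1)^3&=\sigma^7+\sigma^6+\sigma^5+4\sigma^4+2\sigma^3+3\sigma^2+1,\\
 (\sigma+2)^4(\sigma+1)^4&=\sigma^8+2\sigma^7+2\sigma^6+\sigma^4+3\sigma^2+\sigma+1 .
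\end{align*}
The first four steps give
\[
 \sigma^2\longmapsto3\longmapsto1+4\sigma\longmapsto3\longmapsto3+4\sigma .
\]
Each of the next $n-5$ steps has digits $(4,4)$. Such a step sends $1\mapsto3+4\sigma$ and $\sigma\mapsto2+\sigma$, so it exchanges $3+4\sigma$ and $2+\sigma$. It remains to take the constant term of $(\sigma+1)f$. This is $1$ for $f=3+4\sigma$ and $-1$ for $f=2+\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Lemma \ref{lem:gerbe} with $K=1$, integration over $B\mu_{25}^2$ takes the coefficient of $(xu)^{q^2-1}$. Also $e(\Rc_i^\vee)=e(\Rc_i)$. So \eqref{eq:I1} and Lemmas \ref{lem:section} and \ref{lem:power} give
\[
 I_n=2\Coef_{(xu)^M}[W],\qquad M=(q-1)(Q-63)-64 .
\]
The term $1/(u-x)$ in Lemma \ref{lem:W} has the wrong degree to contribute. We replace $x$ by $-x$ and use that $M+127$ is odd. Since $-4=1$ in $\F_5$, we obtain
\begin{equation}\label{eq:I2}
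 I_n=\Coef_{(xu)^{M+127}}\frac{(x+u)^{127}}{x+_Fu}.
\end{equation}

Put $t=u/x$, $\tau=t^Q$ and $C=C(1,\tau)$. The monomial in \eqref{eq:I2} is
\[
 (xu)^{M+127}=x^{126}\,y^{2Q-126}\,t^{126}\,\tau^{5Q-316}.
\]
In $\F_5(t)[[y]]$, Lemma \ref{lem:second} reads
\[
 \frac{x+_Fu}x\equiv1+t+y\big(C-(1+\tau)^4C^Qy^Q\big)\pmod{y^{2Q}}.
\]
We must therefore take the coefficient of $y^{2Q-126}$ in
\[
 \sum_{j\ge0}(-y)^j\big(C-(1+\tau)^4C^Qy^Q\big)^j(1+t)^{126-j}.
\]
Only $j=2Q-126$ and $j=Q-126$ contribute. The second value is odd and congruent to $-1$ modulo $5$. Using $(1+t)^Q=1+\tau$, the two contributions add up to
\[
 (1+t)^{252}\,C^{2Q-127}\,\frac{C-(1+\tau)^5}{(1+\tau)^2}.
\]
Now $C=-\tau(1+\tau)(1+\tau+\tau^2)$ and $C-(1+\tau)^5=-(1+\tau)(1+\tau^2)^2$. With $\sigma=\tau+\tau^{-1}$, the last display becomes
\[
 (1+t)^{252}\,\tau^{5Q-316}\,\sigma^2(\sigma+2)^{Q-64}(\sigma+1)^{2Q-127}.
\]
Since $252<Q$, Lemma \ref{lem:digits} shows that the coefficient of $t^{126}\tau^{5Q-316}$ is $\binom{252}{126}(-1)^{n-1}$. In base $5$ we have $252=2002_5$ and $126=1001_5$, so $\binom{252}{126}\equiv4$. Hence $I_n=(-1)^n$.
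\end{proof}

\section{Dependence on the height}\label{sec:height}

Now $p$ is any odd prime and $q=p^n$. We work in $\Kt(n)$ and set $v_n=1$ in computations. We identify characters $\chi$ of $\TT$ with vectors in $\Z^N$ and write $e(\chi)$ for their Euler classes.

\subsection{Reduction to a quotient of Euler classes}

In Theorem \ref{thm:residue}, the coefficient of $y_i$ lies in $\Kt(n)_{d-|y_i|}$. For large $n$ it vanishes unless $|y_i|=d$. In that case $y_i$ maps to its ordinary homology class, which is independent of $n$. It therefore suffices to prove Theorems \ref{thm:periodic} and \ref{thm:converge} for the numbers
\[
 \rho_n=\Res\Bigg(g\prod_j\frac{\omega(x_j)}{[m](x_j)^K}\Bigg)\in\Z_p,\qquad g=a\kappa,
\]
where $a\in\MU_\TT^*$ is fixed and $g$ has cohomological degree $2N(K-1)$.

\begin{lemma}\label{lem:quotient}
There are homogeneous integer polynomials $A_0,B_0$ in the classes $e(\chi)$, independent of $n$, with the following properties.
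\begin{enumerate}
\item $B_0$ is a product of factors $e(\chi)$ with $\chi\ne0$ and factors $x_i-x_j$ with $i\ne j$.
\item Either $A_0=0$ or $\deg A_0-\deg B_0=N(K-1)$.
\item For each $r$, we have $B_0g\equiv A_0\pmod{p^r}$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (C2) of Section \ref{sec:recall}, there is a product $D$ of Euler classes of nontrivial characters such that $Da$ is a homogeneous polynomial over $\MU^*$ in the classes $e(\chi)$ and $[\PP(\C^j\oplus\chi)]$, $j\ge1$. For large $n$, its coefficients of nonzero degree vanish in $\Kt(n)$.

Let $\chi$ be the standard character of $S^1$, with Euler class $x$. For large $n$, localization and Lemma \ref{lem:additive} give
\[
 [\PP(\C^j\oplus\chi)]=\int_{\PP^{j-1}}\frac1{x+_Fh}+\frac1{(-x)^j}
 \equiv\frac{(-1)^{j-1}}{x^j}+\frac{(-1)^j}{x^j}=0\pmod{p^r}.
\]
By pullback, the same holds for every $\chi$. So $Da$ is congruent to a fixed integer polynomial in the $e(\chi)$. Take $B_0=D\prod_{i<j}(x_i-x_j)$ and use \eqref{eq:kappa}.
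\end{proof}

\subsection{Periodicity}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Work over $R=\Z/p^r$ with $n$ large, so that $\omega=dx$. We use the following observation twice. If a series in $R[[t]]$ has order $o<\infty$ modulo $p$, then it is invertible in $R((t))$, and its inverse has a pole of order at most $ro$. This follows from the geometric series, because $p^r=0$.

Modulo $p$, the series $[m](x)$ has order $q^v$, where $v$ is the $p$-adic valuation of $m$. Put $b=rKq^v$ and
\[
 H=g\prod_j\frac{x_j^b}{[m](x_j)^K}\in R[[x_1,\dots,x_N]].
\]
Then $\rho_n$ is congruent to the coefficient of $(x_1\cdots x_N)^{b-1}$ in $H$. By Lemma \ref{lem:quotient}, we have $BH=A$, where
\[
 A=A_0\prod_jx_j^b,\qquad B=B_0\prod_j[m](x_j)^K .
\]
By Lemma \ref{lem:uniform}, $A$ and $B$ are uniform in the sense of Definition \ref{def:uniform}. The restriction of $e(\chi)$ to the $i$th axis is $[\chi_i](x_i)$. Hence $B$ is nonzero modulo $p$, and its order is bounded by a fixed power of $q$.

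Choose a fixed power $M$ of $q$ that, for large $n$, exceeds both twice this order and $2Nb$. Substitute
\[
 x_j=t^{w_j},\qquad w_j=M^N+M^{j-1}.
\]
We claim that a monomial $x^e$ with $|e|<M/2$ has a different image from every other monomial. If $x^{e'}$ has the same image, then $M^N|e'|\le2M^N|e|$, so $|e'|<M$. Both $e$ and $e'$ are then read off from the lowest $N$ base-$M$ digits of the exponent of $t$. This proves the claim.

After the substitution, $\rho_n$ is therefore the coefficient of $t^{(b-1)\sum w_j}$ in $A/B$, and $B$ has order at most $M^{N+1}$ modulo $p$. For large $L$, changing $A$ and $B$ in degrees at least $q^L$ changes $A/B$ only in degrees at least $q^L-2rM^{N+1}$. Taking $L$ large enough, we may thus replace $A$ and $B$ by fixed $q$-polynomials. Proposition \ref{prop:automaton} now shows that $\rho_n$ is eventually periodic modulo $p^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
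Suppose that $n\to\infty$ and $n\to\nu$. Then $n$ is eventually constant modulo each period in Theorem \ref{thm:periodic}. So $[\Kur]_n$ is a Cauchy sequence, and its limit depends only on $\nu$.

Each listed property holds at every height and passes to the limit. Invariance is proved in \cite[\S6.1]{Yan}, and additivity is clear. Multiplicativity follows from \eqref{eq:closed} by base change and the projection formula. If $G$ acts freely, then \eqref{eq:closed} is the image of a class in $\MU_d(Y)$ that lifts the ordinary virtual class.
\end{proof}

\subsection{Convergence}

Write $\langle\xi\rangle$ for the Teichm\"uller lift of $\xi\in\overline\F_p$.

\begin{proof}[Proof of Theorem \ref{thm:converge}]
We may choose $m$ divisible by $p$ but not by $p^2$. The roots of $[m](x)$ are then the solutions of $x^q=-px$. They are the numbers $\varpi\langle\xi\rangle$, where $\xi\in\F_q$ and $\varpi^{q-1}=-p$. A formal sum of roots is a root, and a root is determined by its class modulo $\varpi^2$. Therefore
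\[
 \varpi\langle\xi\rangle+_F\varpi\langle\xi'\rangle=\varpi\langle\xi+\xi'\rangle .
\]
For large $n$, formula \eqref{eq:sectors} becomes
\begin{equation}\label{eq:Fq}
 \rho_n=m^{-KN}\sum_{\xi\in\F_q^N}\Coef_{(x_1\cdots x_N)^{K-1}}g_\xi,
 \qquad g_\xi(x)=g(\varpi\langle\xi\rangle+_Fx).
\end{equation}

Partition $\F_q^N$ according to the subspace $\{\chi\in\F_p^N:\chi\cdot\xi=0\}$, and fix one part. Suitable $\F_p$-linear forms identify it with the set $\Omega_s(\F_q)$ of $\F_p$-linearly independent $s$-tuples, for some $s$.

Make the substitution $x\mapsto\varpi\langle\xi\rangle+_Fx$ in Lemma \ref{lem:quotient}. Work modulo $p^r$ and up to a fixed degree in $x$. For large $n$, Lemma \ref{lem:additive} shows that $e(\chi)$ becomes $\varpi\langle\chi\cdot\xi\rangle+\chi\cdot x$.

Write $B_0=B'B''$, where $B'$ collects the factors whose constant term is zero. Then $B'$ is a fixed nonzero homogeneous integer polynomial in $x$, say of degree $b$. Each factor of $B''$ has constant term $\varpi$ times a unit. So for large $n$, the coefficients of $1/B''$ up to our fixed degree have valuation at least $-1$. Comparing homogeneous parts gives
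\[
 B'\cdot(g_\xi)_{N(K-1)}\equiv(A_0/B'')_{b+N(K-1)}\pmod{p^{r-1}}.
\]
By Lemma \ref{lem:quotient}(2), the powers of $\varpi$ cancel on the right.

Multiplication by $B'$ is injective on forms of degree $N(K-1)$, so it has a fixed $\mathbb Q$-linear left inverse. Hence the summand in \eqref{eq:Fq} agrees modulo $p^{r-c}$ with a fixed $\mathbb Q$-linear combination of products of the functions
\[
 \langle\chi\cdot\xi\rangle^{\pm1}\quad(\chi\cdot\xi\ne0),\qquad
 (\langle\xi_i\rangle-\langle\xi_j\rangle)^{-1}\quad(\xi_i\ne\xi_j).
\]
Neither the combination nor the constant $c$ depends on $r$ or $n$. By Lemma \ref{lem:sums}, the sum of each such product over $\Omega_s(\F_q)$ converges $p$-adically. Since $r$ is arbitrary, $\rho_n$ converges.
\end{proof}

\part{General Foundations}

\section{A residue formula for virtual classes}\label{sec:residue}

\subsection{Pushforwards and equivariant cobordism}\label{sec:recall}

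An \emph{HKR theory} is a complex-oriented homotopy commutative ring spectrum $E$ whose coefficient ring is complete, local and Noetherian, with residue characteristic $p$, finite height and $p^{-1}E^*\ne0$ \cite[\S5.1.3]{Yan}. The series $[m]_E(x)$ is invertible in the completion of $E^*((x))$ at the maximal ideal of $E^*$. We write $\Res$ for the coefficient of $dx/x$, taken in each variable in turn.

We use the following facts about closed, stably almost complex global quotient orbifolds.
\begin{itemize}
\item[(P1)] In $K(n)$ and in HKR theories, every smooth map has a pushforward, defined by Poincar\'e duality. Pushforwards are functorial and satisfy transverse base change and the projection formula. For representable maps they are the Pontryagin--Thom maps \cite[\S5.3]{Yan}.
\item[(P2)] Let $L(E)$ be the rational Hopkins--Kuhn--Ravenel theory of $E$. The image of $\int_{\mathcal X}a$ in $L(E)^*$ is a sum of $L(E)$-integrals over the HKR sectors of $\mathcal X$. The integrand is the character of $a$ divided by the Euler class of the normal bundle of the sector \cite[\S5.4.2]{Yan}. If $E^*$ has no $p$-torsion, then $E^*\to L(E)^*$ is injective.
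\end{itemize}

The equivariant theory $\MU_H$ of \cite{tD} has Thom classes for complex $H$-bundles, and hence Pontryagin--Thom maps. It maps to Borel $E$-cohomology compatibly with both. We use two structure theorems.
\begin{itemize}
\item[(C1)] For a compact abelian Lie group $H$, the $\MU^*$-module $\MU_H^*$ is free and concentrated in even degrees \cite{Com}.
\item[(C2)] After the Euler classes of nontrivial characters are inverted, $\MU_\TT^*$ is generated as an $\MU^*$-algebra by the classes $e(\chi)^{\pm1}$ and $[\PP(\C^j\oplus\chi)]$ \cite[Theorem 1.1]{Sin}.
\end{itemize}

\subsection{Integration over a product of gerbes}

Let $\lambda_1,\dots,\lambda_N$ be the standard characters of $\TT$. Let $\TT$ act on $S=(S^{2K-1})^N$ through $\lambda_j^m$ on the $j$th factor. The orbifold $\mathcal P=[S/\TT]$ is a $\mu_m^N$-gerbe over $(\PP^{K-1})^N$. The next lemma is a variant of \cite[Proposition 9.2]{Str} and \cite[\S3.2.1]{Yan}.

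\begin{lemma}\label{lem:gerbe}
Let $E$ be an HKR theory without $p$-torsion, or let $E=K(n)$. For $g\in E^*(B\TT)$,
\[
 \int_{\mathcal P}g=\Res\Bigg(g\prod_j\frac{\omega(x_j)}{[m]_E(x_j)^K}\Bigg).
\]
\end{lemma}

\begin{proof}
The case of $K(n)$ follows from that of $\Kt(n)$ by reduction, so assume that $E$ is an HKR theory. The sectors of $\mathcal P$ are indexed by $N$-tuples $\alpha$ of roots of $[m]_E(x)$ in $L(E)^*$. Each sector is a copy of $\mathcal P$ with zero normal bundle, and the character of $g$ on it is $g(\alpha+_Ex)$.

In a rational theory, the pushforward of $1$ from $\mathcal P$ to $(\PP^{K-1})^N$ is $m^{-N}$. The hyperplane classes pull back to $h_j=[m]_E(x_j)$, and $\omega(h_j)=m\,\omega(x_j)$. Mishchenko's formula $\omega=\sum_i[\PP^i]x^i\,dx$ gives $\int_{\PP^{K-1}}\phi(h)=\Res_{h=0}\phi(h)\omega(h)/h^K$. So (P2) yields
\begin{equation}\label{eq:sectors}
 \int_{\mathcal P}g=\sum_\alpha\Res_{x=0}\Bigg(g(\alpha+_Ex)\prod_j\frac{\omega(x_j)}{[m]_E(x_j)^K}\Bigg).
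\end{equation}
Both $\omega$ and $[m]_E$ are invariant under translation by $\alpha$. The term indexed by $\alpha$ is therefore the local residue at $\alpha$ of the form in the statement. After Weierstrass division, the residue theorem identifies the sum of these local residues with $\Res$.
\end{proof}

\begin{lemma}\label{lem:kunneth}
For a finite complex $Y$ with trivial action, the map
\[
 \MU_\TT^*\otimes_{\MU^*}\MU^*(Y)\longrightarrow\MU_\TT^*(S\times Y)
\]
is surjective.
\end{lemma}

\begin{proof}
By (C1) and induction over cells, the source is $\MU_\TT^*(Y)$. Put $e_j=e(\lambda_j^m)$, and let $H_j$ be the common kernel of $\lambda_1^m,\dots,\lambda_j^m$, with $H_0=\TT$. As an $H_{j-1}$-space, the unit circle of $\lambda_j^m$ is $H_{j-1}/H_j$. By evenness, its Gysin sequence is short exact:
\[
 0\longrightarrow\MU^*_{H_{j-1}}\xrightarrow{\ e_j\ }\MU^*_{H_{j-1}}\longrightarrow\MU^*_{H_j}\longrightarrow0 .
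\]
By freeness, it remains exact after tensoring with $\MU^*(Y)$. So $e_1,\dots,e_N$ is a regular sequence on $\MU_\TT^*(Y)$, and hence so is $e_1^K,\dots,e_N^K$. The Gysin sequences of the $N$ spheres now give
\[
 \MU_\TT^*(S\times Y)=\MU_\TT^*(Y)/(e_1^K,\dots,e_N^K).\qedhere
\]
\end{proof}

\subsection{Proof of the residue formula}

\begin{proof}[Proof of Theorem \ref{thm:residue}]
\underline{Step 1: a closed model.}
A finite complex is a retract of a closed stably complex manifold, namely the double of a regular neighborhood in Euclidean space. So we may assume that $Y$ is such a manifold. After a group enlargement, $G=U(N)$. After stabilizing by $\mathcal E$, the obstruction bundle is complex and $T\mathcal T-\mathfrak g$ is stably complex.

Choose a compact invariant neighborhood $\mathcal T_0$ of $s^{-1}(0)$ with smooth boundary, so small that all its stabilizers have exponent dividing $m$. Let $M$ be the smoothed boundary of $\mathcal T_0\times[0,1]$. Then $[M/G]$ is a closed stably almost complex orbifold with a map $f$ to $Y$.

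The interior of $\mathcal T_0$ is an open subset of $M$. On it, the pullback by $s$ of the Thom class of $\mathcal E$ has compact support. Extend this class by zero to $\varepsilon\in\MU_G^*(M)$. Duality is compatible with open embeddings \cite[\S5]{AMS21}, so the definition of the virtual class gives
\begin{equation}\label{eq:closed}
 [\Kur]_E=f_!(\varepsilon)\cap[Y].
\end{equation}

\underline{Step 2: passage to the maximal torus.}
The map $\pi\colon[M/\TT]\to[M/G]$ is a bundle of flag manifolds. For $\phi\in E^*(B\TT)$, the Gysin formula for flag bundles \cite{BE} reads
\[
 \pi_!\phi=\sum_{w\in S_N}w\Bigg(\frac{\phi}{\prod_{i<j}(x_i-_Ex_j)}\Bigg).
\]
By \eqref{eq:kappa} and the Vandermonde identity, $\pi_!\kappa=1$. Hence $f_!(\varepsilon)=(f\pi)_!(\kappa\,\varepsilon)$.

\underline{Step 3: a map to $\mathcal P$.}
Each character $\lambda_j^m$ is trivial on all stabilizers of the $\TT$-action on $M$. By the slice theorem, each orbit has an invariant neighborhood carrying a nowhere vanishing function that transforms by $\lambda_j^m$. Take a finite subcover, multiply by invariant bump functions, and normalize. For some $K$, this gives an equivariant map $h\colon M\to S$. By Lemma \ref{lem:kunneth}, we can write
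\[
 (h,f)_!(\varepsilon)=\sum_ia_i\otimes y_i'\in\MU^*_\TT(S\times Y)
\]
with homogeneous $a_i\in\MU_\TT^*$ and $y_i'\in\MU^*(Y)$. Put $y_i=y_i'\cap[Y]$. None of these choices involves $E$.

The induced map $[M/\TT]\to\mathcal P\times Y$ is representable. So the last display also computes its pushforward in $E$-cohomology. Since $\kappa$ is pulled back from $B\TT$, property (P1) gives
\[
 [\Kur]_E=\sum_i\Big(\int_{\mathcal P}a_i\kappa\Big)\,y_i .
\]
Lemma \ref{lem:gerbe} finishes the proof.
\end{proof}

\section{Algebraic preparations}\label{sec:algebra}

\subsection{The formal group law at large height}

Set $v_n=1$ and $q=p^n$. By \cite[\S3.3]{Yan}, the logarithm of $F$ is
\begin{equation}\label{eq:log}
 \log_F(x)=\sum_{j\ge0}\ell_jx^{q^j},\qquad \ell_j=\prod_{i=1}^j\big(p-p^{q^i}\big)^{-1}.
\end{equation}
In particular, $p^j\ell_j\equiv1\pmod{p^{q-1}}$.

\begin{lemma}\label{lem:additive}
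We have $\omega\equiv dx\pmod{p^{n-1}}$, and $[\zeta](x)=\zeta x$ for $\zeta\in\mu_{p-1}\subset\Z_p$. For $1\le r<n$,
\[
 x+_Fy\equiv x+y\pmod{p^r,\ y^{p^{n-r}}}.
\]
\end{lemma}

\begin{proof}
The first claim holds because $\omega=\log_F'(x)\,dx$ and $q^j\ell_j$ has valuation $(n-1)j$. The second holds because $\log_F(\zeta x)=\zeta\log_F(x)$. For the third, note that
\[
 \partial_yF=\frac{\log_F'(y)}{\log_F'(F)}\equiv1\pmod{p^{n-1}}.
\]
So $j$ times the coefficient of $y^j$ in $F-x-y$ is divisible by $p^{n-1}$.
\end{proof}

\begin{definition}\label{def:uniform}
An \emph{exponent} is a polynomial in $\Z[1/p][q]$ with nonnegative coefficients and integer constant term. For large $n$, its value at $q=p^n$ is a nonnegative integer. A \emph{$q$-polynomial} is a finite sum of terms $c\,x_1^{e_1(q)}\cdots x_N^{e_N(q)}$, where $c\in\Z$ and the $e_i$ are exponents.

A sequence $f_n\in\Z_p[[x_1,\dots,x_N]]$ is \emph{uniform} if the following holds for all $r$ and $L$. There is a $q$-polynomial that, for all large $n$, is congruent to $f_n$ modulo $p^r$ and terms of degree at least $q^L$.
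\end{definition}

Uniform sequences form a ring. They remain uniform under substitutions $x_j=t^{w_j(q)}$, where the $w_j$ are nonzero exponents.

\begin{lemma}\label{lem:uniform}
For every $\chi\in\Z^N$, the sequence of Euler classes $e(\chi)$ is uniform.
\end{lemma}

\begin{proof}
Fix $r$ and $L$, and put $k=r+L$ and $f=e(\chi)$. We have $\log_Ff=\sum_l\chi_l\log_Fx_l$. So for large $n$,
\begin{equation}\label{eq:recursion}
 p^Lf\equiv p^L\,\chi\cdot x+\sum_{j=1}^{L-1}p^{L-j}\Big(\sum_l\chi_lx_l^{q^j}-f^{q^j}\Big)
 \pmod{p^k}
\end{equation}
in degrees below $q^L$.

Let $d_i=\min(q^L,(q/p^k)^i)$. We show by induction that $f$ is congruent to a $q$-polynomial $P_i$ modulo $p^r$ in degrees below $d_i$. Take $P_0=0$. Given $P_i$, we have $f^{q^j/p^k}\equiv P_i(x^{q^j/p^k})\pmod p$ in degrees below $d_{i+1}$. In the same degrees, it follows that
\[
 f^{q^j}\equiv P_i\big(x^{q^j/p^k}\big)^{p^k}\pmod{p^k}.
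\]
By \eqref{eq:recursion}, $p^Lf$ is then congruent to a $q$-polynomial modulo $p^k$ in degrees below $d_{i+1}$.

Collect equal terms of this $q$-polynomial, and discard those whose degree is eventually at least $d_{i+1}$. For large $n$, the remaining monomials are distinct and have degree below $d_{i+1}$. Their coefficients are therefore divisible by $p^L$. Dividing by $p^L$ gives $P_{i+1}$. Finally, $d_{L+1}=q^L$ for large $n$.
\end{proof}

\subsection{Coefficients of quotients of \texorpdfstring{$q$}{q}-polynomials}

\begin{proposition}\label{prop:automaton}
Let $R=\Z/p^r$ and $c\in\Z[q]$. Let $A,B$ be $q$-polynomials in one variable $t$, with $B\not\equiv0\pmod p$ for large $n$. Then the coefficient of $t^{c(q)}$ in $A/B\in R((t))$ is an eventually periodic function of $n$.
\end{proposition}

\begin{proof}
\underline{Step 1: a sum over the solutions of a linear equation.}
Write $B=B'+pB''$, where the monomials of $B'$ are distinct and have unit coefficients. Then $1/B=\sum_{i<r}(-pB'')^i/(B')^{i+1}$. So we may replace $B$ by $(B')^r$, whose lowest term has a unit coefficient. Divide by that term and treat the monomials of $A$ separately. We are reduced to the case
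\[
 A=1,\qquad B=1-\sum_{j=1}^sb_jt^{w_j(q)},
\]
where now $c,w_j\in\Z[1/p][q]$, and each $w_j(q)$ is a positive integer for large $n$.

Put $D=1-\sum_jb_jT_j$, and write $1/D=\sum_{k\in\mathbb N^s}\alpha(k)T^k$. The required coefficient is
\begin{equation}\label{eq:S}
 \sum_{k\,:\ \sum_jk_jw_j(q)=c(q)}\alpha(k).
\end{equation}
There is a fixed $L$ such that, for large $n$, every solution has all $k_j<q^L$. Write
\[
 k=\sum_{i<L}k^{(i)}q^i,\qquad k^{(i)}\in\{0,\dots,q-1\}^s .
\]
Multiplying the equation by a power of $p$, we may assume $c,w_j\in\Z[q]$.

\underline{Step 2: the summand.}
This step is the standard argument of \cite{DL,RY}. For $\delta\in\{0,\dots,p-1\}^s$, define $\Lambda_\delta(\sum a_kT^k)=\sum a_{pk+\delta}T^k$. Put $e=p^{r-1}$, and let $V$ be the finite $R$-module of series $P/D^e$ with $\deg P\le e$. It contains $1/D$. Since $D(T)^{pe}=D(T^p)^e$ over $R$, we have
\[
 \Lambda_\delta(P/D^e)=\Lambda_\delta\big(PD^{(p-1)e}\big)/D^e\in V .
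\]
Let $\Phi_i\in\operatorname{End}(V)$ be the composite of the operators $\Lambda_\delta$ for the $n$ digit vectors of $k^{(i)}$, with the lowest digit applied first. Then $\alpha(k)$ is the constant term of $\Phi_{L-1}\cdots\Phi_0(1/D)$.

\underline{Step 3: the equation.}
Collecting powers of $q$ turns the equation in \eqref{eq:S} into $\sum_{h=0}^Hl_hq^h=0$. Here the $l_h$ are affine functions of the $sL$ numbers $k^{(i)}_j$, with fixed integer coefficients. The equation holds if and only if there are integers $\gamma_0,\dots,\gamma_{H+1}$ with
\begin{equation}\label{eq:carry}
 \gamma_0=\gamma_{H+1}=0,\qquad l_h+\gamma_h=q\,\gamma_{h+1}\quad(0\le h\le H).
\end{equation}
These integers are unique. They are bounded independently of $n$, because $l_h=O(q)$. So it suffices to treat the part of \eqref{eq:S} with a fixed $\gamma$.

Read the base-$p$ digits of all the $k_j^{(i)}$ in parallel, lowest first. This identifies $k$ with a word of length $n$ in the alphabet $\{0,\dots,p-1\}^{sL}$. Start with $\sigma_h=l_h(0)+\gamma_h$. On reading a letter $\delta$, replace $\sigma_h$ by
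\[
 \big(\sigma_h+l_h(\delta)-l_h(0)\big)/p,
\]
and reject the word if this is not an integer. The $\sigma_h$ remain bounded. Condition \eqref{eq:carry} holds exactly when the word is not rejected and ends with $\sigma_h=\gamma_{h+1}$ for all $h$.

\underline{Step 4: conclusion.}
The numbers $\sigma_h$ and the partial composites of the $\Phi_i$ take finitely many values. They are the states of a finite automaton that does not depend on $n$. Our sum is a fixed $R$-linear combination of the numbers of words of length $n$ ending in each state. These numbers are entries of the $n$th power of a fixed integer matrix. Modulo $p^r$, the powers of a matrix are eventually periodic.
\end{proof}

\subsection{Sums over finite fields}

Let $\Omega_s(k)$ be the set of $\F_p$-linearly independent $s$-tuples in a field $k$ of characteristic $p$. Fix $r$. Let $R_s$ be the ring $(\Z/p^r)[b_1,\dots,b_s]$ with all linear forms that are nonzero modulo $p$ inverted. Let $\mathcal F_s$ consist of the functions
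\[
 \Omega_s(\overline\F_p)\to W(\overline\F_p)/p^r,\qquad
 \xi\mapsto\phi\big(\langle\xi_1^{1/p^k}\rangle,\dots,\langle\xi_s^{1/p^k}\rangle\big),
\]
for $\phi\in R_s$ and $k\ge0$, where $W(\overline\F_p)$ is the ring of Witt vectors.

A polynomial congruent modulo $p$ to a product of nonzero linear forms is a unit of $R_s$. So $k$ can always be increased, and $\mathcal F_s$ is a ring. For a linear form $v=\sum_i v_i\xi_i$ with $v_i\in\Z$, we have
\[
 \langle v\rangle\equiv\Big(\sum_iv_i\langle\xi_i^{1/p^r}\rangle\Big)^{p^r}\pmod{p^r}.
\]
It follows that $\langle v\rangle\in\mathcal F_s$ and that $\langle v\rangle-\sum_iv_i\langle\xi_i\rangle\in p\mathcal F_s$. It also follows that $\langle v\rangle-\langle v'\rangle$ is a unit of $\mathcal F_s$ when $v$ and $v'$ are distinct modulo $p$.

\begin{lemma}\label{lem:sums}
For $\phi\in\mathcal F_s$, the sum $\sum_{\xi\in\Omega_s(\F_{p^n})}\phi(\xi)$ is independent of $n$ for large $n$.
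\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Frobenius permutes $\Omega_s(\F_q)$, so we may take $k=0$.

Let $V$ be the $\F_p$-span of $\xi_1,\dots,\xi_{s-1}$, and put $b=\langle\xi_s\rangle$. Up to a unit, each denominator of $\phi$ is congruent modulo $p$ either to a unit of $\mathcal F_{s-1}$ or to some $b-\langle v\rangle$ with $v\in V$. We expand in geometric series and then in partial fractions. This writes $\phi$ as an $\mathcal F_{s-1}$-linear combination of the functions $b^j$ with $j\ge0$ and $(b-\langle v\rangle)^{-j}$ with $j\ge1$.

For fixed $j$ and large $n$, we claim that
\[
 \sum_{\xi_s\in\F_q}\langle\xi_s\rangle^j\equiv0,\qquad
 \sum_{\xi_s\in\F_q\setminus\{v\}}\big(\langle\xi_s\rangle-\langle v\rangle\big)^{-j}\equiv0\pmod{p^r}.
\]
The first sum is $q$ or $0$. For the second, the numbers $\langle\xi_s\rangle-\langle v\rangle$ are the roots of
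\[
 \frac{(T+\langle v\rangle)^q-T-\langle v\rangle}{T}\equiv-1\pmod{p^r,\ T^{j+1}}.
\]
The first $j$ elementary symmetric functions of their reciprocals therefore vanish modulo $p^r$. By Newton's identities, so does the $j$th power sum.

Thus the sum of each of these functions over $\xi_s\in\F_q\setminus V$ is minus the sum of its values at the points of $V$ where it is defined. This is an element of $\mathcal F_{s-1}$ that does not depend on $n$. The induction hypothesis finishes the proof.
\end{proof}

\end{document}
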